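\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bimim}{\operatorname{bimim}}
\newcommand{\bimimw}{\operatorname{bimimw}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pin}[1]{\langle #1\rangle}

\title{Locally checkable problems on digraphs of bounded bi-mim-width\\ without a decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bi-mim-width is a directed version of mim-width. Jaffke, Kwon, and Telle proved that directed locally checkable problems, such as \textsc{Kernel}, \textsc{Dominating Set}, and \textsc{Directed $H$-Homomorphism}, are solvable in polynomial time when the input comes with a branch decomposition of bounded bi-mim-width.

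We show that the decomposition is not needed. Each of these problems can be solved in time $n^{O(w^2)}$ on $n$-vertex digraphs of bi-mim-width $w\ge1$, by an algorithm that receives neither a decomposition nor the value of $w$. In particular, \textsc{Independent Set} and \textsc{Dominating Set} are solvable in polynomial time on every class of undirected graphs of bounded mim-width.

Unless $\mathrm{P}=\mathrm{NP}$, this cannot be achieved by first computing a decomposition: for every $K\ge3$, we prove that it is NP-hard to distinguish graphs of linear mim-width at most $2$ from graphs of mim-width at least $K$. We also lower the bound on the linear bi-mim-width of reflexive $H$-digraphs from $12|E(H)|$ to $4|E(H)|+2$, where the factor $4$ is best possible.
\end{abstract}

\section{Introduction}

An undirected graph has \emph{mim-width} at most $w$ if its vertex set can be recursively split along cuts in which the crossing edges contain no induced matching of size $w+1$. This parameter is due to Vatshelle~\cite{Vatshelle}. It is bounded on interval graphs, permutation graphs, and many other intersection graph classes~\cite{BV,FGR}. Bui-Xuan, Telle, and Vatshelle~\cite{BTV} solved the locally checkable vertex subset (LCVS) and vertex partition (LCVP) problems of Telle and Proskurowski~\cite{TP} in time $n^{O(w)}$, given a branch decomposition of mim-width $w$.

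Jaffke, Kwon, and Telle~\cite{JKT} extended this theory to digraphs. Their parameter, \emph{bi-mim-width}, adds up the largest induced matchings in the two directions of a cut. In a \emph{directed LCVP problem}, one seeks a partition $(X_1,\dots,X_q)$ of the vertices such that every $v\in X_i$ satisfies $|N^+(v)\cap X_j|\in\mu^+_{i,j}$ and $|N^-(v)\cap X_j|\in\mu^-_{i,j}$ for all $j$. Here the $\mu^\pm_{i,j}$ are fixed finite or co-finite subsets of $\mathbb N$. In a \emph{directed LCVS problem}, $q=2$, only the numbers of neighbors in $X_1$ are restricted, and $|X_1|$ is to be minimized or maximized. The first main theorem of~\cite{JKT} solves these problems in time $n^{O(w)}$, again given a branch decomposition of width $w$. For the same reason, most applications to intersection digraphs in~\cite{JKT} need a representation as part of the input.

Whether this assumption can be dropped has been open even for undirected graphs. Bergougnoux, Korhonen, and Razgon~\cite{BKR} point out that no polynomial-time algorithm was known for \textsc{Independent Set} on graphs of bounded mim-width. They give an algorithm for that problem which needs no decomposition and runs in time $n^{O(w\log^2 n)}$, even when $w$ is the smaller parameter sim-width. We remove the assumption for all locally checkable problems.

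\begin{mainthm}\label{thm:main}
Every directed LCVS or LCVP problem can be solved on an $n$-vertex digraph $G$ in time $n^{O(w^2)}$, where $w=\max\{1,\bimimw(G)\}$. The input consists of $G$ alone.
\end{mainthm}

The algorithm is correct on every digraph, and the width appears only in the bound on its running time. It also allows weights, lists, and constraints that vary from vertex to vertex (Theorem~\ref{thm:general}). The price is an exponent that is quadratic in $w$ instead of linear. The second main theorem of~\cite{JKT}, in which neighborhoods are replaced by balls of radius $r$, improves in the same way.

\begin{mainthm}\label{thm:distance}
The distance-$r$ variant of every directed LCVS or LCVP problem can be solved in time $n^{O(r^2w^2)}$, with $w$ as above and with no decomposition given.
\end{mainthm}

The obvious route to Theorem~\ref{thm:main} would be to compute a decomposition of width $f(w)$ in XP time, for some function $f$. Computing mim-width exactly is W[1]-hard~\cite{SV}. Bergougnoux, Bonnet, and Duron~\cite{BBD} showed that it is NP-hard to distinguish linear mim-width at most $1211$ from sim-width at least $1216$. Dupr\'e la Tour, Lafond, and Ndiaye~\cite{DLN} showed that recognizing mim-width at most $2$ is NP-hard, and Bonnet~\cite{Bonnet} ruled out polynomial-time constant-factor approximations unless $\mathrm P=\mathrm{NP}$. These results leave room for an XP algorithm with a large function $f$. We exclude this, which also answers the corresponding question for sim-width~\cite[Question~1]{KKST}.

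\begin{mainthm}\label{thm:hard}
For every integer $K\ge3$, it is NP-hard to distinguish undirected graphs of linear mim-width at most $2$ from undirected graphs of sim-width, and hence mim-width, at least $K$. Thus, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm finds decompositions of bounded bi-mim-width for all digraphs of linear bi-mim-width at most $4$.
\end{mainthm}

Among the classes studied in~\cite{JKT} are the reflexive $H$-digraphs, which were shown there to have linear bi-mim-width at most $12|E(H)|$. We determine the optimal factor.

\begin{mainthm}\label{thm:H}
Let $H$ be an undirected graph.
\begin{enumerate}
\item[(i)] Every reflexive $H$-digraph has linear bi-mim-width at most $4|E(H)|+2$, and a representation yields such a decomposition in polynomial time.
\item[(ii)] If $H$ is connected, then some reflexive $H$-digraph has bi-mim-width at least $4(|E(H)|-|V(H)|+1)$. Taking $H$ complete shows that the factor $4$ in (i) cannot be lowered.
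\end{enumerate}
\end{mainthm}

All the digraph classes in the next statement have bounded bi-mim-width by~\cite{JKT}. Undirected graphs are covered by replacing each edge with two opposite edges.

\begin{maincor}
For fixed $H$, all directed LCVS and LCVP problems, and their variants for any fixed distance, are solvable in polynomial time on adjusted permutation digraphs, adjusted rooted directed path digraphs, reflexive $H$-digraphs, and nice $H$-convex digraphs, with no representation given. Their undirected counterparts are solvable in polynomial time on every class of bounded mim-width.
\end{maincor}

For example, graphs of twin-width at most $2$ have mim-width at most $8$~\cite{BC}. So \textsc{Independent Set}, \textsc{Dominating Set}, and \textsc{$3$-Coloring} are solvable on them in polynomial time without a contraction sequence.

Our algorithm keeps a table of short statements about the optimal solution, and deletes those it can refute by local consistency or by an exchange argument. Using consistency to avoid computing a decomposition is an idea from constraint satisfaction; see Chen and Dalmau~\cite{CD}. Breaking ties lexicographically, so that independently found partial solutions fit together, is borrowed from the container and carver methods~\cite{ACPRS,CMPPR}. The main new step is Lemma~\ref{lem:close}. It shows that a statement mentioning $O(w^2)$ vertices suffices to make the two sides of a cut independent of each other.

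Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:width} recalls bi-mim-width and proves Theorem~\ref{thm:hard}, and Section~\ref{sec:H} proves Theorem~\ref{thm:H}. Theorems~\ref{thm:main} and~\ref{thm:distance} are proved in Section~\ref{sec:alg}, which can be read directly after Lemma~\ref{lem:rep}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. For the graph or digraph $G$ under discussion, $V=V(G)$, $n=|V|$, and $\bar A=V\setminus A$.

\paragraph*{Undirected graphs.}
Undirected graphs are finite and simple. The \emph{biorientation} of such a graph has the edges $(u,v)$ and $(v,u)$ for each edge $uv$. The chromatic number is denoted by $\chi$.

\paragraph*{Digraphs.}
Digraphs are finite and may have loops. The sets of out-neighbors and in-neighbors of $v$ are $N^+(v)$ and $N^-(v)$. For $\eps\in\{+,-\}$ and $Z,A\subseteq V$, let
\[
N^\eps(Z)=\bigcup_{z\in Z}N^\eps(z),\qquad
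E^\eps(A)=\{(v,u): v\in A,\ u\in N^\eps(v)\setminus A\}.
\]
We write $N^\eps_A(v)$ for the set of vertices of $N^\eps(v)$ that lie on the other side of the cut $(A,\bar A)$ from $v$. Two pairs $(v,u),(v',u')\in E^\eps(A)$ are \emph{independent} if $u'\notin N^\eps(v)$ and $u\notin N^\eps(v')$. For $\cE\subseteq E^\eps(A)$, let $\nu(\cE)$ be the largest number of pairwise independent pairs in $\cE$. Thus $\nu(E^+(A))$ is the size of a largest induced matching in the bipartite digraph of edges from $A$ to $\bar A$.

\paragraph*{Branch decompositions.}
A \emph{branch decomposition} of $G$ is a tree whose internal nodes have degree $3$ and whose leaves are identified with $V$. Each edge of the tree defines a cut of $G$. It is standard that for every $Y\subseteq V$ with $|Y|\ge2$, one of these cuts has at least $|Y|/3$ elements of $Y$ on each side. The decomposition is \emph{linear} if the tree is a caterpillar. An ordering of $V$ gives a linear decomposition whose cuts split off a prefix or a single vertex.

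We root a decomposition at a new node subdividing one of its edges. Every internal node then has two children, and $V_t$ denotes the set of leaves below the node $t$.

\section{Bi-mim-width}\label{sec:width}

\subsection{Definition and representatives}

\begin{definition}[Bi-mim-width~\cite{JKT}]
For a digraph $G$ and $A\subseteq V$, let
\[\bimim(A)=\nu(E^\eps(A))+\nu(E^\eps(\bar A)),\]
which does not depend on the choice of $\eps$. The width of a branch decomposition is the maximum of $\bimim(A)$ over its cuts $(A,\bar A)$. The \emph{bi-mim-width} $\bimimw(G)$ is the least width of a branch decomposition, and the \emph{linear bi-mim-width} is the least width of a linear one.
\end{definition}

For an undirected graph, (linear) \emph{mim-width} is defined in the same way, where the value of a cut is the size of a largest induced matching in the bipartite graph of crossing edges. The same cut of the biorientation has exactly twice this value. For \emph{sim-width}~\cite{KKST}, the matching of crossing edges must be induced in the whole graph, so sim-width is at most mim-width.

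The next lemma is the usual argument for small representatives~\cite{BV}, in the form that we need.

\begin{lemma}\label{lem:rep}
Let $\bimim(A)\le k$, $\eps\in\{+,-\}$, and $d\ge1$.
\begin{enumerate}
\item[(a)] Every $U\subseteq A$ has a subset $Z$ with $|Z|\le k$ and $N^\eps(Z)\setminus A=N^\eps(U)\setminus A$.
\item[(b)] Every $S\subseteq V$ has a subset $P$ with $|P|\le dk$ such that, for all $v\in V$,
\[\min\{d,|N^\eps_A(v)\cap P|\}=\min\{d,|N^\eps_A(v)\cap S|\}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take an inclusion-minimal $Z\subseteq U$ with $N^\eps(Z)\setminus A=N^\eps(U)\setminus A$. Each $z\in Z$ has some $u_z\in N^\eps(z)\setminus A$ outside $N^\eps(Z\setminus\{z\})$. The pairs $(z,u_z)$ are pairwise independent, so $|Z|\le k$.

For (b), set $S_1=S$. For $i\in[d]$, let $P_i$ be an inclusion-minimal subset of $S_i$ that meets every set $N^\eps_A(v)$ met by $S_i$, and set $S_{i+1}=S_i\setminus P_i$. For each $u\in P_i$ there is a vertex $v_u$ with $N^\eps_A(v_u)\cap P_i=\{u\}$. The pairs $(v_u,u)$ in $E^\eps(A)$ are pairwise independent, and so are those in $E^\eps(\bar A)$. Hence $|P_i|\le k$. Let $P=P_1\cup\dots\cup P_d$. If $N^\eps_A(v)\cap S$ is not contained in $P$, then $N^\eps_A(v)$ meets every $S_i$, and therefore each of the $d$ disjoint sets $P_i$.
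\end{proof}

\subsection{Hardness of approximation}

We reduce from the following gap problem.

\begin{theorem}[Feige and Kilian~\cite{FK}, derandomized by Zuckerman~\cite{Zuckerman}]\label{thm:chi}
For every $\eta>0$, it is NP-hard to distinguish $p$-vertex graphs $J$ with $\chi(J)\le p^\eta$ from those with $\chi(J)\ge p^{1-\eta}$.
\end{theorem}

The graph built below extends the quartet gadget of~\cite{DLN} from two paths to $K$ paths. The combination of coloring hardness with Ramsey's theorem follows the lower bound of Chekuri and Khanna~\cite{CK} for vector scheduling.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $\eta=1/(3K)$, and let $J$ be an instance of Theorem~\ref{thm:chi}. We may assume that $p$ is large in terms of $K$. Set $c=\lfloor p^\eta\rfloor$.

A \emph{point} is a pair $(x,i)\in V(J)\times[6cK]$, and $i$ is its \emph{level}. A \emph{link} is a set of two points whose levels differ by at most one, and its level is the minimum of their levels. A \emph{bundle} is a set of $K$ links of one of the following types:
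\begin{enumerate}
\item[(1)] the links $\{(x,i),(x,i+1)\}$ with $x\in Q$, for some $i<6cK$ and some $K$-clique $Q$ of $J$;
\item[(2)] any $K$ links whose levels pairwise differ by at least $2c$.
\end{enumerate}
The links of a bundle are pairwise disjoint.

The graph $G$ contains the points as an independent set. For every bundle $\beta$ and every link $\{y,z\}\in\beta$, we add two vertices $u_{\beta,y}$ and $u_{\beta,z}$, said to \emph{belong to} $\beta$, and the path $y\,u_{\beta,y}\,u_{\beta,z}\,z$. Finally, we join every two vertices that belong to different bundles. As $K$ is fixed, this takes polynomial time.

\medskip
(Case 1. $\chi(J)\le p^\eta$.)
Let $\sigma\colon V(J)\to\{0,\dots,c-1\}$ be a proper coloring, and give the point $(x,i)$ the \emph{key} $i+2\sigma(x)$. Sort the points by key, and place all vertices $u_{\beta,y}$ directly after $y$. The keys of the links of any one bundle span pairwise disjoint intervals. For type (1) this holds because $\sigma$ is injective on $Q$. For type (2) it holds because a link of level $i$ has its keys in $[i,i+2c-1]$.

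Consider a prefix $A$ of this ordering. For each bundle $\beta$, at most one edge with both ends belonging to $\beta$ crosses $(A,\bar A)$. Also, only the last point in $A$ can be a point incident with a crossing edge. Suppose that $a_1b_1,a_2b_2,a_3b_3$, with all $a_i\in A$, form an induced matching in the bipartite graph of crossing edges. We may assume that none of these vertices, except possibly $a_1$, is a point. Let $b_1$ belong to $\beta$. Then $a_2$ and $a_3$ belong to $\beta$, as they are not adjacent to $b_1$. So do $b_3$ and $b_2$, as they are not adjacent to $a_2$ and $a_3$, respectively. Now $a_2b_2$ and $a_3b_3$ are two crossing edges within $\beta$, a contradiction. Hence $G$ has linear mim-width at most $2$.

\medskip
(Case 2. $\chi(J)\ge p^{1-\eta}$.)
Suppose that $G$ has a decomposition of sim-width less than $K$, and take one of its cuts with at least a third of the points on each side. Call a link \emph{broken} if its points lie on different sides. The $K$ paths of a bundle are disjoint and have no edges between them, and the path of a broken link contains a crossing edge. So no bundle consists of broken links only.

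Let $\Lambda$ be the set of levels of broken links. By the bundles of type (2), $\Lambda$ has fewer than $K$ elements in each residue class modulo $2c$. Thus $|\Lambda|<2cK$, and fewer than a third of the points have their level in $\Lambda$. Every other level lies entirely on one side of the cut. It follows that each side contains an entire level. Hence, for each $x\in V(J)$, we can choose $i(x)\in\Lambda$ such that the link $\{(x,i(x)),(x,i(x)+1)\}$ is broken. By the bundles of type (1), the map $x\mapsto i(x)$ partitions $V(J)$ into fewer than $2cK$ sets, none of which contains a $K$-clique.

Let $\ell=\lceil p^{1/K}\rceil$. The Ramsey bound $R(K,\ell)\le\binom{K+\ell-2}{K-1}\le\ell^{K-1}$ lets us remove independent sets of size $\ell$ from any one part until fewer than $\ell^{K-1}$ of its vertices remain. Therefore
\[\chi(J)\le 2cK\,(p/\ell+\ell^{K-1})=O_K(p^{1-2\eta}),\]
a contradiction for large $p$. Hence $G$ has sim-width at least $K$.

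\medskip
For the last assertion, suppose that an algorithm always finds a decomposition of width less than $2K$. Run it, within its time bound, on the biorientation of $G$, and check the width of its output in time $n^{O(K)}$. The check succeeds in Case~1 and fails in Case~2.
\end{proof}

\section{Reflexive $H$-digraphs}\label{sec:H}

\begin{definition}[Reflexive $H$-digraph~\cite{JKT}]
A \emph{representation} of a digraph $G$ as an \emph{$H$-digraph} consists of a subdivision $F$ of $H$ and connected subgraphs $S_v,T_v$ of $F$ for $v\in V$, such that $(v,u)\in E(G)$ exactly when $S_v$ and $T_u$ share a vertex. The digraph is \emph{reflexive} if $S_v$ meets $T_v$ for every $v$.
\end{definition}

\begin{proposition}
Theorem~\ref{thm:H}(i) holds.
\end{proposition}
\begin{proof}
Orderings for different components of $H$ can be concatenated, and an isolated vertex of $H$ gives a complete digraph, of width at most $2$. So assume that $H$ is connected and has $m\ge1$ edges. Let $Q_1,\dots,Q_m$ be the corresponding paths of $F$, each ordered from one end to the other. For each $v\in V$, choose a common vertex $\alpha_v$ of $S_v$ and $T_v$, and an index $i(v)$ with $\alpha_v\in Q_{i(v)}$. Order $V$ first by $i(v)$ and then by the position of $\alpha_v$ on $Q_{i(v)}$, breaking ties arbitrarily.

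Let $A$ be a prefix with last vertex $v$, and set $\theta=\alpha_v$. Let $(x_1,y_1),\dots,(x_h,y_h)\in E^+(A)$ be pairwise independent, and choose $z_l\in S_{x_l}\cap T_{y_l}$. The subgraph $W_l=S_{x_l}\cup T_{y_l}$ is connected, and by independence it contains no $z_{l'}$ with $l'\ne l$. In particular, $z_1,\dots,z_h$ are distinct. Call $z_l$ \emph{inner} if it lies strictly between two others on some $Q_i$. At most $2m$ of them are not inner.

If $z_l$ is inner on $Q_i$, then $W_l$ is a subpath of the interior of $Q_i$. This subpath contains $\alpha_{x_l}$ and $\alpha_{y_l}$, so $i=i(v)$ and $\alpha_{x_l}\le\theta\le\alpha_{y_l}$. Thus $\theta\in W_l$. If there were two inner vertices $z_l<z_{l'}$, we would get $z_l<\theta<z_{l'}$. Then both $T_{y_l}$ and $S_{x_{l'}}$ would contain $\theta$, contradicting independence. Hence $\nu(E^+(A))\le2m+1$. Exchanging the roles of the sets $S$ and $T$ gives $\nu(E^-(A))\le 2m+1$, and so $\bimim(A)\le4m+2$.
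\end{proof}

\begin{proposition}
Theorem~\ref{thm:H}(ii) holds.
\end{proposition}
\begin{proof}
We may assume that $m=|E(H)|\ge1$. Set $h=2(m-|V(H)|+1)\le 2m$, and let $F$ be obtained by subdividing each edge of $H$ exactly $50m$ times. Let $G$ be the reflexive $H$-digraph with one vertex for every pair $(S,T)$ of intersecting connected subgraphs of $F$. For $z\in V(F)$, write $\hat z$ for the vertex $(\{z\},\{z\})$.

Consider a decomposition of $G$. We want a cut of value at least $2h$, so we may assume that the width is less than $4m$. Let $t$ be a lowest node such that $A=V_t$ contains at least $16m$ vertices $\hat z$. Then $A$ contains at most $32m$ of them.

Call $z$ \emph{good} if all vertices of the forms $(S,\{z\})$ and $(\{z\},S)$ lie on the same side of $(A,\bar A)$ as $\hat z$. For each $z$ that is not good, choose a vertex witnessing this. Divide these $z$ into four groups according to the side of $\hat z$ and the form of the witness. There is an edge from $\hat z$ to $(S,\{z'\})$ exactly when $z=z'$, and the same holds for an edge from $(\{z'\},S)$ to $\hat z$. So each group gives an induced matching in one direction of the cut, and fewer than $16m$ vertices of $F$ are not good.

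Hence there is a good $a$ with $\hat a\in A$. Moreover, each subdivided edge has two good interior vertices $z$ with $\hat z\notin A$. Take a spanning tree of $H$ whose subdivision contains $a$. Choose two such vertices on each edge outside this tree, and call them $z_1,\dots,z_h$. The subdivided spanning tree extends to a subtree of $F$ in which all $z_l$ are leaves. Let $R_l$ be the path from $a$ to $z_l$ in this subtree, so that $z_{l'}\in R_l$ exactly when $l=l'$.

Since $a$ is good, both $(R_l,\{a\})$ and $(\{a\},R_l)$ lie in $A$. The edges from $(R_l,\{a\})$ to $\hat z_l$ form an induced matching of size $h$ in one direction, and the edges from $\hat z_l$ to $(\{a\},R_l)$ form one in the other. Thus $\bimim(A)\ge2h$.
\end{proof}

\section{Algorithms without a decomposition}\label{sec:alg}

\subsection{Local instances}

We treat subset and partition problems together.

\begin{definition}
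Fix integers $q\ge2$ and $d\ge1$. A \emph{coloring} of a set $C\subseteq V$ is any map $C\to[q]$. The \emph{view} of a vertex $v$ in a coloring $f$ of $V$ consists of $f(v)$ and the numbers
\[\min\{d,|N^\eps(v)\cap f^{-1}(j)|\}\qquad(\eps\in\{+,-\},\ j\in[q]).\]
A \emph{local instance} consists of a digraph $G$, a set of \emph{permitted} views for each vertex, and integer costs $c(v,j)$. The cost of a coloring $g$ of $C$ is $\sum_{v\in C}c(v,g(v))$. A coloring of $V$ is \emph{feasible} if the view of every vertex is permitted.
\end{definition}

\begin{theorem}\label{thm:general}
For fixed $q$ and $d$, there is an algorithm that, given a local instance $I$, finds a feasible coloring of minimum cost or correctly reports that there is none. It runs in time $n^{O(qdw^2)}\cdot|I|^{O(1)}$, where $w=\max\{1,\bimimw(G)\}$.
\end{theorem}

We make three assumptions. First, $n\ge q$, since smaller instances can be solved by brute force. Second, $G$ has no loops. Loops do not affect the width, and the view of $v$ without its loop determines its view with the loop, so we can delete them and adjust the permitted views. Third, we write $V=\{v_1,\dots,v_n\}$ and replace $c(v_i,j)$ by
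\[q^n c(v_i,j)+(j-1)q^{i-1}.\]
An optimal coloring for the new costs is optimal for the old ones, and \emph{distinct colorings of the same set now have distinct costs}. If the instance has a feasible coloring, we denote the unique optimal one by $f^*$.

\subsection{Clues and contexts}

The algorithm works in stages $k=1,2,\dots$. For stage $k$, let
\[s=12qk\qquad\text{and}\qquad M=3s+3.\]

\begin{definition}
A \emph{clue} is a triple $(j,P,F)$ with $j\in[q]$, $P\subseteq V$, $|P|\le dk$, and
\[F=\bigl(N^\eps(Z)\cap N^\eps(Z')\bigr)\setminus P\]
for some $\eps\in\{+,-\}$ and some $Z,Z'\subseteq V$ of size at most $k$. A coloring of $V$ \emph{satisfies} the clue if it gives color $j$ to every vertex of $P$ and to no vertex of $F$. A \emph{context} is a set of at most $M$ clues, and it is satisfied if all its clues are.
\end{definition}

Taking $Z=\emptyset$ shows that $F=\emptyset$ is allowed. We write $\pin{v,j}$ for the clue $(j,\{v\},\emptyset)$, and $\kappa+\gamma$ for $\kappa\cup\{\gamma\}$. For a context $\kappa$, let $P_j(\kappa)$ and $F_j(\kappa)$ be the unions of the sets $P$ and $F$, respectively, over its clues $(j,P,F)$. We say that $\kappa$ \emph{refines} $\lambda$ if $P_j(\kappa)\supseteq P_j(\lambda)$ and $F_j(\kappa)\supseteq F_j(\lambda)$ for all $j$. Note that a context restricts the color of each vertex separately.

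We next record which vertices can still influence each other once a context is assumed.

\begin{definition}
A pair $(v,u)$ with $u\in N^\eps(v)$ is \emph{$(\eps,j)$-open} under a context $\lambda$ if
\[|N^\eps(v)\cap P_j(\lambda)|<d\qquad\text{and}\qquad u\notin P_j(\lambda)\cup F_j(\lambda).\]
Consider the undirected graph on $V$ that joins $v$ and $u$ whenever $(v,u)$ is $(\eps,j)$-open for some $\eps$ and $j$. The vertex sets of its components are the \emph{components of $\lambda$}. We say that $\lambda$ \emph{separates} $A$ if $A$ is a union of components of $\lambda$. A coloring of a component $C$ is \emph{$\lambda$-valid} if it extends to a coloring of $V$ that satisfies $\lambda$ and gives every vertex of $C$ a permitted view.
\end{definition}

A pair that is open under a context is also open under each of its subsets. We identify a clue $\gamma$ with the context $\{\gamma\}$.

\begin{observation}\label{obs:exchange}
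Let $C$ be a component of $\lambda$. Whether a coloring $g$ of $C$ is $\lambda$-valid can be tested in polynomial time. If it is, and $f$ is a feasible coloring satisfying $\lambda$, then replacing $f$ by $g$ on $C$ gives a feasible coloring.
\end{observation}
\begin{proof}
Suppose that two colorings satisfy $\lambda$ and agree on the component containing a vertex $v$. Fix $\eps$ and $j$. If $|N^\eps(v)\cap P_j(\lambda)|\ge d$, then the corresponding entry of the view of $v$ is $d$ in both colorings. Otherwise, each $u\in N^\eps(v)$ lies in $P_j(\lambda)$, in $F_j(\lambda)$, or in the component of $v$, so it has color $j$ in both colorings or in neither. Thus $v$ has the same view in both.

To test validity, it therefore suffices to try one extension of $g$ that satisfies $\lambda$, chosen vertex by vertex if there is any. For the second claim, the new coloring satisfies $\lambda$. The vertices of $C$ have permitted views because $g$ is valid, and all other vertices keep their views.
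\end{proof}

\subsection{The algorithm}

At the start of a stage, all contexts are \emph{live}. A context that has been deleted is \emph{dead}. A live context $\kappa$ with $|\kappa|<M$ \emph{forces} a coloring $g$ of a set $C$ if, for each $v\in C$, the context $\kappa+\pin{v,j}$ is live exactly for $j=g(v)$. A context forces at most one coloring of $C$.

As long as possible, and in any order, we delete a live context $\kappa$ to which one of the following rules applies.
\begin{enumerate}
\item[(D1)] No coloring satisfies $\kappa$, or $\kappa$ refines a dead context.
\item[(D2)] $|\kappa|<M$, and for some vertex $v$, the context $\kappa+\pin{v,j}$ is dead for every $j\in[q]$.
\item[(D3)] $|\kappa|<M$, and there is a clue $\gamma=(j,P,F)$ with $P\subseteq P_j(\kappa)$ such that $\kappa+\gamma$ is dead and $\kappa+\pin{u,j}$ is dead for every $u\in F$.
\item[(D4)] $\kappa$ refines a context $\lambda$ and forces a coloring $g$ of a component $C$ of $\lambda$. Moreover, either $g$ is not $\lambda$-valid, or some context forces a $\lambda$-valid coloring of $C$ that is cheaper than $g$.
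\end{enumerate}
When no rule applies, we inspect the empty context. If it is dead, we report that there is no feasible coloring. If it forces a coloring $f$ of $V$, we output $f$ if it is feasible, and otherwise report that there is no feasible coloring. In the remaining case we go to stage $k+1$.

\begin{lemma}\label{lem:sound}
If there is a feasible coloring, then no context satisfied by $f^*$ is ever deleted. Consequently, any answer that the algorithm gives is correct.
\end{lemma}
\begin{proof}
Suppose that $\kappa$ is the first context satisfied by $f^*$ to be deleted in some stage. Rule (D1) does not apply, because $f^*$ satisfies every context that $\kappa$ refines. Rule (D2) does not apply, because $\kappa+\pin{v,f^*(v)}$ is live. In (D3), the coloring $f^*$ has color $j$ on $P$, so it satisfies either $\gamma$ or some $\pin{u,j}$ with $u\in F$. Hence this rule does not apply either.

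In (D4), the forced coloring $g$ must be $f^*|_C$, and $f^*$ satisfies $\lambda$. Thus $g$ is $\lambda$-valid. By Observation~\ref{obs:exchange}, a cheaper $\lambda$-valid coloring of $C$ would give a feasible coloring cheaper than $f^*$. So no rule applies to $\kappa$, a contradiction.

In particular, if $f^*$ exists, then the empty context stays live and can force no coloring of $V$ other than $f^*$. If $f^*$ does not exist, the only answer that the algorithm can give is that there is no feasible coloring.
\end{proof}

\subsection{Separating a cut}\label{sec:separate}

It remains to show that the algorithm stops in time. In this subsection and the next, we assume that $k\ge\bimimw(G)$ and fix a rooted decomposition of width at most $k$, which is used only in the analysis. The words live and dead refer to the end of stage $k$, when no rule applies. In particular, by (D1), \emph{every context refined by a live context is live}.

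We show that a live context with room for enough further clues has a live extension that separates a prescribed cut. For the next two lemmas, fix a set $A$ with $\bimim(A)\le k$, a sign $\eps$, and a color $j$. We omit the superscript $\eps$, and write open for $(\eps,j)$-open.

\begin{definition}
A clue $\gamma$ \emph{splits} a set $X\subseteq V$ if any two pairs $(v,u),(v',u')\in E(A)$ that are open under $\gamma$ and have $v\in X$ and $v'\notin X$ are independent.
\end{definition}

\begin{lemma}\label{lem:split}
Let $\kappa$ be live with $|\kappa|\le M-2$, and let $\bimim(X)\le k$.
\begin{enumerate}
\item[(a)] There is a clue $\gamma$ such that $\kappa+\gamma$ is live and $\gamma$ splits $X$.
\item[(b)] If $X=\{x\}$, there is a clue $\gamma$ such that $\kappa+\gamma$ is live and no pair $(x,u)$ is open under $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a set $P$ \emph{admissible} if $|P|\le dk$ and $\kappa_P=\kappa+(j,P,\emptyset)$ is live. The empty set is admissible, because $\kappa$ refines $\kappa_\emptyset$. Choose an admissible $P$ that maximizes
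\[\Phi(P)=\sum_{v\in V}\min\{d,|N_X(v)\cap P|\},\]
and let
\[U=\{v\in V:|N(v)\cap P|<d\},\qquad D=\Bigl(\bigcup_{v\in U}N_X(v)\Bigr)\setminus P.\]

We claim that $\kappa_P+\pin{u,j}$ is dead for every $u\in D$. Indeed, $\Phi(P\cup\{u\})>\Phi(P)$. By Lemma~\ref{lem:rep}(b) for the cut $(X,\bar X)$, there is $P'\subseteq P\cup\{u\}$ with $|P'|\le dk$ and $\Phi(P')=\Phi(P\cup\{u\})$. By the choice of $P$, the context $\kappa_{P'}$ is dead. The claim follows, since $\kappa_P+\pin{u,j}$ refines $\kappa_{P'}$.

Now let $\gamma=(j,P,F)$ be any clue with $F\subseteq D$. As (D3) does not apply to $\kappa_P$, the context $\kappa_P+\gamma$ is live, and hence so is $\kappa+\gamma$. It remains to choose $F$.

For (a), let $U_1=U\cap A\cap X$ and $U_2=(U\cap A)\setminus X$. Lemma~\ref{lem:rep}(a) for the cut $(A,\bar A)$ gives sets $Z_i\subseteq U_i$ of size at most $k$ with $N(Z_i)\setminus A=N(U_i)\setminus A$. Set
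\[F=\bigl(N(Z_1)\cap N(Z_2)\bigr)\setminus P.\]
A vertex of $F\setminus X$ lies in $N_X(z)$ for some $z\in Z_1$, and a vertex of $F\cap X$ lies in $N_X(z)$ for some $z\in Z_2$. Thus $F\subseteq D$. Let $(v,u),(v',u')\in E(A)$ be open under $\gamma$, with $v\in X$ and $v'\notin X$. Then $v\in U_1$ and $v'\in U_2$. If $u\in N(v')$, then $u$ lies in both $N(U_1)\setminus A$ and $N(U_2)\setminus A$, and so $u\in P\cup F$. This is impossible, because $(v,u)$ is open. In the same way $u'\notin N(v)$. Hence $\gamma$ splits $X$.

For (b), take $F=\emptyset$ if $x\notin U$. If $x\in U$, take $F=N(x)\setminus P$, which arises from $Z=Z'=\{x\}$. There are no loops, so $N(x)=N_X(x)$ and $F\subseteq D$. In both cases no pair $(x,u)$ is open.
\end{proof}

We now use three clues at a time to divide the open pairs into two groups with smaller induced matchings. Let $\tau(0)=0$ and $\tau(h)=6h-3$ for $h\ge1$. For integers $0\le h_1,h_2<h$ with $h_1+h_2\le h$, we have
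\begin{equation}\label{eq:tau}
3+\tau(h_1)+\tau(h_2)\le\tau(h).
\end{equation}
Indeed, the left side is at most $6h-3$, $6h-6$, or $3$ when two, one, or none of $h_1,h_2$ are positive, respectively.

\begin{lemma}\label{lem:close}
Let $\cE\subseteq E(A)$ and $h=\nu(\cE)$, and let $\kappa$ be live with $|\kappa|+\tau(h)\le M-2$. Then there is a set $\Gamma$ of at most $\tau(h)$ clues such that $\kappa\cup\Gamma$ is live and no pair of $\cE$ is open under $\Gamma$.
\end{lemma}
\begin{proof}
We use induction on $h$. If $h=0$, then $\cE$ is empty and we take $\Gamma=\emptyset$. Let $h\ge1$, so that $|\kappa|\le M-5$.

Call a node $t$ of the decomposition \emph{heavy} if there is a clue $\gamma$ such that $\kappa+\gamma$ is live and every pair $(v,u)\in\cE$ that is open under $\gamma$ has $v\in V_t$. The root is heavy, as witnessed by $(j,\emptyset,\emptyset)$. Choose a heavy node $t$ with no heavy child, and let $\gamma$ be its witness.

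If $t$ is a leaf, apply Lemma~\ref{lem:split}(b) to $\kappa+\gamma$ and $V_t$. Together with $\gamma$, the resulting clue forms the required set $\Gamma$.

Otherwise, let $a$ and $b$ be the children of $t$. Applying Lemma~\ref{lem:split}(a) twice, we obtain clues $\gamma_a$ and $\gamma_b$ that split $V_a$ and $V_b$, respectively, such that $\kappa\cup\Gamma_0$ is live for $\Gamma_0=\{\gamma,\gamma_a,\gamma_b\}$. Every pair $(v,u)\in\cE$ that is open under $\Gamma_0$ has $v\in V_a$ or $v\in V_b$. Divide these pairs accordingly into $\cE_a$ and $\cE_b$, and let $h_a=\nu(\cE_a)$ and $h_b=\nu(\cE_b)$. Since $\gamma_a$ splits $V_a$, every pair of $\cE_a$ is independent of every pair of $\cE_b$. Thus $h_a+h_b\le h$.

The context $\kappa+\gamma_a$ is live, but $a$ is not heavy. So some pair $(v,u)\in\cE$ with $v\notin V_a$ is open under $\gamma_a$. Since $\gamma_a$ splits $V_a$, this pair is independent of every pair of $\cE_a$, and therefore $h_a<h$. In the same way $h_b<h$.

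Apply the induction hypothesis to $\cE_a$ and $\kappa\cup\Gamma_0$ to obtain $\Gamma_a$, and then to $\cE_b$ and $\kappa\cup\Gamma_0\cup\Gamma_a$ to obtain $\Gamma_b$. By~\eqref{eq:tau}, the size condition holds both times, and $\Gamma=\Gamma_0\cup\Gamma_a\cup\Gamma_b$ has at most $\tau(h)$ clues. The context $\kappa\cup\Gamma$ is live, and no pair of $\cE$ is open under $\Gamma$.
\end{proof}

\begin{corollary}\label{cor:separate}
Let $\bimim(A)\le k$, and let $\kappa$ be live with $|\kappa|\le 2s+1$. Then there is a set $\Gamma$ of at most $s$ clues such that $\kappa\cup\Gamma$ is live and $\Gamma$ separates $A$.
\end{corollary}
\begin{proof}
For each of the $2q$ choices of $(\eps,j)$ in turn, apply Lemma~\ref{lem:close} to $E^\eps(A)$ and then, with $\bar A$ in place of $A$, to $E^\eps(\bar A)$. Each time, add the new clues to the current context. One choice of $(\eps,j)$ uses at most $6\bimim(A)\le6k$ clues, so the total is at most $s$. The size condition of the lemma always holds, since $3s+1=M-2$. Under the set $\Gamma$ of all new clues, no pair crossing $(A,\bar A)$ is open for any $\eps$ and $j$.
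\end{proof}

\subsection{Termination and running time}

In Corollary~\ref{cor:separate}, the set $\Gamma$ separates $A$ without the help of $\kappa$. We can therefore forget $\kappa$ when passing to a child in the decomposition, which keeps contexts small.

\begin{lemma}\label{lem:force}
Let $t$ be a node of the decomposition, and let $\lambda$ be a live context with $|\lambda|\le s$ that separates $V_t$. Then $\lambda$ forces a coloring of $V_t$.
\end{lemma}
\begin{proof}
We use induction on the height of $t$. By (D2), each vertex $v$ has at least one color $j$ for which $\lambda+\pin{v,j}$ is live. Suppose for a contradiction that some $v\in V_t$ has two such colors $j_1\ne j_2$. We claim that for each $i\in[2]$, some live context $\kappa_i\supseteq\lambda+\pin{v,j_i}$ forces a coloring of $V_t$.

If $t$ is a leaf, then $V_t=\{v\}$, and $\kappa_i=\lambda+\pin{v,j_i}$ works by (D1). Otherwise, let $a$ and $b$ be the children of $t$. Two applications of Corollary~\ref{cor:separate} give a live context
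\[\kappa_i=(\lambda+\pin{v,j_i})\cup\Gamma_a\cup\Gamma_b,\]
where $\Gamma_a$ and $\Gamma_b$ have at most $s$ clues each and separate $V_a$ and $V_b$, respectively. Note that $|\kappa_i|\le3s+1<M$. The context $\Gamma_a$ is live, so by induction it forces a coloring $g_a$ of $V_a$. For $u\in V_a$ and $j\ne g_a(u)$, the context $\kappa_i+\pin{u,j}$ is dead, because it refines the dead context $\Gamma_a+\pin{u,j}$. By (D2), $\kappa_i+\pin{u,g_a(u)}$ is live. Thus $\kappa_i$ forces $g_a$. The same argument applies to $V_b$, which proves the claim.

Let $C$ be the component of $\lambda$ containing $v$. Since $\lambda$ separates $V_t$, we have $C\subseteq V_t$. So $\kappa_i$ forces a coloring $g_i$ of $C$, and $g_i(v)=j_i$. Both $g_1$ and $g_2$ are $\lambda$-valid, because (D4) applies to neither $\kappa_1$ nor $\kappa_2$. They are distinct and hence have distinct costs. But then (D4) applies to the context that forces the more expensive one, a contradiction.
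\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The algorithm is correct by Lemma~\ref{lem:sound}. Suppose that it reaches stage $k=w$. The empty context separates $V$. By Lemma~\ref{lem:force} applied to the root, at the end of this stage the empty context is dead or forces a coloring of $V$. So the algorithm stops at stage $w$ or earlier.

At stage $k$ there are at most $2q(n+1)^{(d+2)k}=n^{O(dk)}$ clues, and hence $n^{O(dkM)}=n^{O(qdk^2)}$ contexts. Each context is deleted at most once. To find an applicable rule, it suffices to try all choices of at most three contexts, a clue, and a vertex. Each test takes time polynomial in $|I|$ and the number of contexts, using Observation~\ref{obs:exchange} for (D4). Summing over $k\le w$ gives the stated bound.
\end{proof}

\subsection{Locally checkable problems and their distance variants}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:distance}]
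Choose $d\ge1$ such that each set $\mu^\pm_{i,j}$ contains all or none of the integers that are at least $d$. Regard a partition as a coloring, adding a forbidden second color if $q=1$. The condition at a vertex then depends only on its view, whether or not loops are counted. For an LCVP problem, let all costs be zero. For an LCVS problem, let $c(v,2)=0$, and let $c(v,1)$ be $1$ when minimizing and $-1$ when maximizing. Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:general}.

The distance-$r$ variant is a local instance on the power $G^r$, which has an edge $(u,v)$ whenever $G$ has a directed path of length at most $r$ from $u$ to $v$. Jaffke, Kwon, and Telle~\cite[Section~3]{JKT} proved that $\bimimw(G^r)\le r\cdot\bimimw(G)$. Applying Theorem~\ref{thm:general} to $G^r$ gives Theorem~\ref{thm:distance}.
\end{proof}

\section{Conclusion}

We showed that bounded bi-mim-width alone makes locally checkable problems solvable in polynomial time, although finding a decomposition of bounded width is NP-hard. To obtain such algorithms on a new class of graphs or digraphs, it is now enough to bound its width, even by a non-constructive argument.

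Our exponent is $O(w^2)$, compared with $O(w)$ when a decomposition is supplied. The loss comes from Corollary~\ref{cor:separate}, which uses $O(w)$ clues with $O(w)$ vertices each. We do not know whether a linear exponent is possible. We have also not treated problems with global constraints, such as \textsc{Feedback Vertex Set} on undirected graphs, and it would be interesting to extend the deletion rules to them.

\end{document}
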